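\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem*{theorem*}{Theorem}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
 \newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
 \newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}

\title[Arakelov inequalities up to isogeny]{Arakelov inequalities up to isogeny in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

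\begin{document}

\begin{abstract}
We first prove that a semistable abelian variety of dimension $g$ over a function field of characteristic $p$ is isogenous to one whose height is at most an explicit constant times the logarithmic canonical degree of the base. This establishes the inequality conjectured by Hindry and Pacheco after an isogeny, which cannot be avoided. For large $p$ our constant is of size $p^{g-1}$, while in characteristic zero it is $g/2$. We then study heights of lattices in $F$-isocrystals and show that exponential growth really occurs. For every odd $p$ and every $r\geq1$ we construct an isogeny class of dimension $6r$ which requires a constant larger than $4p^r/(r(r+1))$. In particular the classical Arakelov inequality fails in every odd characteristic, even up to isogeny.
\end{abstract}

\maketitle

\section*{Introduction}
Over the complex numbers the height of a family of abelian varieties is controlled by the topology of its base. Let $C$ be a smooth projective curve of genus $\gamma$ with function field $K$, and let $A$ be a semistable abelian variety of dimension $g$ over $K$. Write $h(A)$ for the degree of its Hodge bundle and $S$ for its set of places of bad reduction, and put
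\[\chi:=2\gamma-2+|S|,\qquad \chi^+:=\max(\chi,0).\]
In characteristic zero the Arakelov inequality of Faltings \cite{fal} and Deligne \cite{del} says that $h(A)\leq\frac g2\chi^+$. It is the function field case of the generalized Szpiro conjecture. This paper is about what remains of this inequality in characteristic $p>0$.

A Frobenius twist multiplies $h(A)$ by $p$ and does not change $S$. For elliptic curves this is the only obstruction, see \cite{szp}. In higher dimension Lu, Sheng and Zuo \cite{l-s-z} obtained an inequality under a $W_2$-lifting assumption, and noted that no general formulation was known. A conjecture of Hindry and Pacheco \cite{h-p1,h-p2}, as stated by Looper and Yap in \cite[Conj.~1.4]{l-y}, predicts that
\[h(A)\leq c(g,K)\,(|S|+1)\]
if $p$ is large in terms of $g$ and $A$ has trivial trace and non-zero Kodaira--Spencer map. Read literally, this is contradicted by the products $\mc E\times\mc E^{(p^n)}$, where $\mc E$ is a semistable elliptic curve with non-zero Kodaira--Spencer map. So one has to allow $A$ to move in its isogeny class.

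This is the point of view of Bakker, Shankar and Tsimerman \cite[Thm.~1.2]{b-s-t}. They show that the principally polarized abelian schemes of dimension $g$ over a fixed curve over $\FF_q$ or $\overline\FF_p$ have bounded height up to polarized $p$-power isogeny. Their bound comes from a finiteness theorem for $F$-isocrystals, and its dependence on $C$, $S$, $g$ and $p$ is not explicit. We do not keep track of polarizations. After preparations in the first section, we prove in the second section a bound which is explicit and linear in $\chi$.

\begin{theorem*}(See Theorem \ref{upper})
Assume that the ground field is perfect of characteristic $p>0$. Then there is an isogeny $A\to A'$ over $K$ of $p$-power degree such that
\[h(A')\leq\Bigl(1+\frac{2(g-1)}{p-1}\Bigr)\frac{p^g-1}{p-1}\,\chi^+.\]
\end{theorem*}

Thus the inequality of Hindry and Pacheco holds for some member of every semistable isogeny class, with no condition on $p$, on the trace or on the Kodaira--Spencer map. For ordinary abelian varieties with irreducible $p$-torsion their conjecture holds as stated, see Corollary \ref{ordinary}. The proof compares the Harder--Narasimhan filtration of the Hodge bundle with two kinds of isogenies. The first kind, the quotient by a $p$-Lie subalgebra of positive degree, was used in this way by R\"ossler \cite{ros} and Yuan \cite{yua}, see also \cite{g-l-p}. The second kind is a partial Frobenius descent along a horizontal subbundle.

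One might expect that a better choice of $A'$ restores the constant $g/2$, or at least a constant independent of $p$. The last two sections show that this is false.

\begin{theorem*}(See Theorem \ref{lower})
Let $p$ be an odd prime and $r\geq1$. There are a smooth projective curve $C$ of genus $\gamma\geq2$ over $\overline\FF_p$ and an abelian scheme $B$ of dimension $6r$ over $C$, such that every abelian variety $B'$ isogenous to $B$ over $K$ satisfies
\[h(B')\geq\frac{4\,(r+p+p^2+\dots+p^r)}{r(r+1)}\,(2\gamma-2).\]
\end{theorem*}

For $r=1$ the right hand side is $2(p+1)\chi$, whereas the classical bound is $3\chi$. Together the two theorems show that, for odd $p$, the best constant in an Arakelov inequality up to isogeny grows like $p^{\Theta(g)}$, see Corollary \ref{constant}. We do not determine the exact exponent, and we prove no lower bound for $p=2$.

The abelian scheme $B$ is a twisted symmetric square of an abelian scheme over a curve in a unitary Shimura variety. Abelian varieties with such non-minuscule monodromy were constructed by B\"ultel \cite{bul1,bul2}, and the case $r=1$ should be compared with the sixfolds of \cite[Thm.~1.1]{bul2}. The device of separating two signatures by a Frobenius twist, so that one can form a tensor product in characteristic zero as in Mumford's example \cite{mum2}, also goes back to B\"ultel's work. The new point is a lower bound for the height over the whole isogeny class. We prove it in the third section by comparing an arbitrary Dieudonn\'e lattice with a lattice whose reduction is semistable, in the spirit of Langton \cite{lang}. The abelian schemes are constructed in the last section.

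\section{Hodge bundles of semistable abelian varieties}

\subsection{The height and the Gauss--Manin connection}
Let $k$ be a perfect field of characteristic $p>0$, let $C$ be a smooth projective geometrically connected curve of genus $\gamma$ over $k$, and let $K=k(C)$. We write $F$ for the absolute Frobenius. A subsheaf of a sheaf with connection is called \textbf{horizontal} if it is stable under the connection. For a vector bundle on $C$, we denote by $\mu_{\max}$ and $\mu_{\min}$ its largest and smallest Harder--Narasimhan slope.

Let $A$ be a semistable abelian variety of dimension $g\geq1$ over $K$, and let $S$, $\chi$ and $\chi^+$ be as in the introduction. These depend only on the isogeny class of $A$, and $\chi=\deg\Omega^1_C(\log S)$.

\begin{defn}
Let $\mc A$ be the identity component of the N\'eron model of $A$ over $C$. The \textbf{Hodge bundle} $\omega_A$ is the dual of $\Lie\mc A$, and the \textbf{height} of $A$ is $h(A):=\deg\omega_A$.
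\end{defn}

We write $A^t$ for the dual abelian variety, and $\mc A^t$ for the identity component of its N\'eron model. One has $h(A)\geq0$ by \cite[Chap.~V, Prop.~2.2]{f-c}, and $h(A^t)=h(A)$ by \cite[Chap.~IX, 2.4]{mor}. The Verschiebung $\mc A^{(p)}\to\mc A$ induces a linear map
\[v:\omega_A\to F^*\omega_A,\]
whose dual is the $p$-th power map $F^*\Lie\mc A\to\Lie\mc A$. Let $\nabla$ be the Gauss--Manin connection on $H^1_{\mr{dR}}(A/K)$.

\begin{lem}\label{logpoles}
\begin{enumerate}[(1)]
\item The Kodaira--Spencer map of $A$ extends to a linear map $\theta:\omega_A\to\Lie\mc A^t\otimes\Omega^1_C(\log S)$.
\item If $s$ is a local section of $\omega_A$ with $\theta(s)=0$, then $\nabla s$ is a local section of $\omega_A\otimes\Omega^1_C(\log S)$.
\end{enumerate}
\end{lem}
\begin{proof}
Both assertions pass from a product to its factors. Replacing $A$ by $(A\times A^t)^4$, we may assume by Zarhin's trick that $A$ is principally polarized. Let $n\geq3$ be prime to $p$. Since $A$ is semistable, the cover of $C$ which trivializes $A[n]$ is tame, and it is \'etale outside $S$. The formation of $\omega_A$ and of $\Omega^1_C(\log S)$ commutes with this cover. So we may also assume that $A$ has a level $n$ structure.

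Now $\mc A$ is the pullback of the universal semi-abelian scheme along a map from $C$ to a smooth toroidal compactification of the Siegel moduli space, and the preimage of the boundary is supported on $S$. By \cite[Chap.~VI, Thm.~1.1 and Thm.~4.2]{f-c}, the de Rham cohomology extends over this compactification as a vector bundle with logarithmic connection, compatibly with the Hodge filtration. Its pullback is an extension of $\Lie\mc A^t$ by $\omega_A$ on which $\nabla$ has logarithmic poles along $S$. This gives (1) and (2).
\end{proof}

\subsection{Two ways of lowering the height}
A subbundle of $\Lie\mc A$ is called \textbf{$p$-closed} if it is stable under the $p$-th power map. The following lemma is well known, cf.\ \cite{ros,yua}.

\begin{lem}\label{quotient}
Let $\fg\subset\Lie\mc A$ be a $p$-closed subbundle, and let $G\subset A$ be the subgroup scheme killed by Frobenius whose Lie algebra is $\fg_K$. Then the kernel of $\omega_{A/G}\to\omega_A$ is a subbundle isomorphic to $F^*\fg^\vee$, and
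\[h(A/G)=h(A)-(p-1)\deg\fg.\]
\end{lem}
\begin{proof}
The bundle $\fg$ is the Lie algebra of a finite flat subgroup scheme $\mc G$ of the Frobenius kernel $\mc A[F]$. The quotient $\mc B:=\mc A/\mc G$ is semi-abelian, so it is the identity component of the N\'eron model of $A/G$.

The relative Frobenius factors as $\mc A\to\mc B\to\mc A^{(p)}$. The kernel of the second map is $\mc A[F]/\mc G$, whose Lie algebra is $\Lie\mc A/\fg$ on every fibre. Hence the image of $\Lie\mc B$ in $F^*\Lie\mc A$ is a subbundle of the same rank as $\fg$. It lies in $F^*\fg$, because the composition $\mc B\to\mc A^{(p)}\to\mc B^{(p)}$ is the Frobenius of $\mc B$. We obtain an exact sequence
\[0\to\fg\to\Lie\mc A\to\Lie\mc B\to F^*\fg\to0,\]
from which both assertions follow.
\end{proof}

\begin{defn}
A subbundle $U\subset\omega_A$ is called \textbf{admissible} if $U_K$ is horizontal in $H^1_{\mr{dR}}(A/K)$ and $v(U)\subset F^*U$.
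\end{defn}

\begin{lem}\label{descent}
Let $U\subset\omega_A$ be admissible. Then there is an isogeny $f:A'\to A$ over $K$ of $p$-power degree such that
\[h(A')=h(A)-\frac{p-1}{p}\deg U.\]
\end{lem}
\begin{proof}
The field $K$ has a finite $p$-basis. By \cite[Main Thm.~1]{dej}, the contravariant Dieudonn\'e functor is therefore an anti-equivalence between $p$-divisible groups and Dieudonn\'e crystals over $K$. Let $D$ be the value of the crystal of $A[p^\infty]$ on a Cohen ring of $K$. Then $D/pD=H^1_{\mr{dR}}(A/K)$. Modulo $p$, the Frobenius $\Phi:F^*D\to D$ has kernel $F^*\omega_{A,K}$, and the Verschiebung $D\to F^*D$ restricts to $v$. Put
\[D':=\{x\in p^{-1}D\mid (px\bmod pD)\in U_K\}.\]
Since $U$ is admissible, $D'$ is stable under the connection and the Verschiebung. Since $U\subset\omega_A$, we have $\Phi(F^*D')\subset D$. So $D'$ is the crystal of a $p$-divisible group $\Gamma$. The inclusions $pD'\subset D\subset D'$ give isogenies $A[p^\infty]\to\Gamma\to A[p^\infty]$ with composition $p$. Let $A'$ be the quotient of $A$ by the kernel of the first one. Then the second one comes from an isogeny $f:A'\to A$.

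The inclusion $\Phi(F^*D')\subset D$ says that the Frobenius of $\Gamma$ factors through $f$. Hence $\ker f$ is killed by Frobenius, and its Lie algebra extends to a $p$-closed subbundle $\fg\subset\Lie\mc A'$. The kernel of $f^*$ on de Rham cohomology is $pD'/pD=U_K$. So the kernel of $\omega_A\to\omega_{A'}$ is a subbundle with generic fibre $U_K$, and is therefore equal to $U$. Lemma \ref{quotient} now gives $\deg U=-p\deg\fg$ and $h(A)=h(A')-(p-1)\deg\fg$.
\end{proof}

\section{The Arakelov inequality up to isogeny}
We keep the notation of the previous section, and put
\[\kappa(g,p):=\Bigl(1+\frac{2(g-1)}{p-1}\Bigr)\frac{p^g-1}{p-1}.\]

\begin{prop}\label{slopes}
Assume that $\Lie\mc A^t$ has no $p$-closed subbundle of positive degree, and that $\omega_A$ has no admissible subbundle of positive degree. Then $h(A)\leq\kappa(g,p)\chi^+$.
\end{prop}
\begin{proof}
Put $c:=(g-1)\chi^+/(p-1)$. By Lemma \ref{frobenius}, a vector bundle $\mc V$ of rank at most $g$ satisfies
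\begin{equation}\label{frobslopes}
\begin{split}
\mu_{\max}(F^*\mc V)&\leq p\mu_{\max}(\mc V)+(p-1)c,\\
\mu_{\min}(F^*\mc V)&\geq p\mu_{\min}(\mc V)-(p-1)c.
\end{split}
\end{equation}

Step 1: We have $\mu_{\max}(\Lie\mc A^t)\leq c$. Let $\fg$ be the first step of the Harder--Narasimhan filtration of $\Lie\mc A^t$, and suppose that its slope $a$ is larger than $c$. Then $\mu_{\min}(F^*\fg)\geq pa-(p-1)c>a$, so there is no non-zero map $F^*\fg\to\Lie\mc A^t/\fg$. Thus $\fg$ is $p$-closed of positive degree, a contradiction.

Step 2: The slopes of $\omega_A$. Let $\mu_1\geq\dots\geq\mu_g$ be the Harder--Narasimhan slopes of $\omega_A$, repeated according to rank. Put
\[m_j:=p^{g-j}(\chi^++2c)-c.\]
Then $m_g=\chi^++c$, and for $j<g$ we have
\[m_j=pm_{j+1}+(p-1)c\geq m_{j+1}+\chi^+.\]
We claim that $\mu_j\leq m_j$ for all $j$. If not, let $j$ be the largest index with $\mu_j>m_j$. Either $j=g$ or $\mu_{j+1}\leq m_{j+1}<\mu_j$. In both cases the Harder--Narasimhan filtration has a step $U$ of rank $j$, and $\mu_{\min}(U)=\mu_j>0$. By Step 1,
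\[\mu_j>\chi^++c\geq\mu_{\max}\bigl(\Lie\mc A^t\otimes\Omega^1_C(\log S)\bigr),\]
so $\theta(U)=0$. If $j=g$, this shows that $U$ is admissible. If $j<g$, then $\nabla$ and $v$ induce linear maps
\[U\to(\omega_A/U)\otimes\Omega^1_C(\log S),\qquad U\to F^*(\omega_A/U),\]
the first one by Lemma \ref{logpoles} (2). The slopes of the first target are at most $m_{j+1}+\chi^+\leq m_j$. By (\ref{frobslopes}), those of the second are at most $pm_{j+1}+(p-1)c=m_j$. Both maps therefore vanish, and $U$ is again admissible. As $\deg U>0$, this contradicts our assumption and proves the claim.

Summing over $j$ gives $h(A)\leq(\chi^++2c)(p^g-1)/(p-1)=\kappa(g,p)\chi^+$.
\end{proof}

\begin{thm}\label{upper}
Let $A$ be a semistable abelian variety of dimension $g$ over $K$. Then there is an isogeny $A\to A'$ over $K$ of $p$-power degree with $h(A')\leq\kappa(g,p)\chi^+$.
\end{thm}
\begin{proof}
Being related by an isogeny of $p$-power degree is an equivalence relation, and heights are non-negative integers. Choose $A'$ of minimal height in the class of $A$. By Lemma \ref{descent}, $\omega_{A'}$ has no admissible subbundle of positive degree. Duality preserves heights, so $A'^t$ has minimal height in its own class. By Lemma \ref{quotient}, $\Lie\mc A'^t$ has no $p$-closed subbundle of positive degree. Now apply Proposition \ref{slopes} to $A'$.
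\end{proof}

\begin{cor}\label{ordinary}
Assume that $A$ is semistable and ordinary, that its Kodaira--Spencer map is non-zero, and that $A[p](\overline K)$ is an irreducible Galois module. Then $h(A)\leq\kappa(g,p)\chi^+$.
\end{cor}
\begin{proof}
Since $A^t$ is isogenous to $A$, the module $A^t[p](\overline K)$ is also irreducible, by the Brauer--Nesbitt theorem. The multiplicative group schemes $A[F]$ and $A^t[F]$ are Cartier dual to the \'etale quotients of $A^t[p]$ and $A[p]$, so they are simple over $K$. Hence $\Lie\mc A$ and $\Lie\mc A^t$ have no non-zero proper $p$-closed subbundles. The bundle $\Lie\mc A^t$ itself has degree $-h(A)\leq0$. The annihilator of an admissible subbundle is $p$-closed, and $\omega_A$ is not admissible as $\theta\neq0$. So Proposition \ref{slopes} applies.
\end{proof}

\section{Heights of lattices in $F$-isocrystals}

\subsection{The relative degree of two lattices}
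In this section $k$ is algebraically closed, and we fix a smooth proper formal lift $\mc C$ of $C$ to $W(k)$. By a crystal we mean a coherent $\mc O_{\mc C}$-module with a topologically quasi-nilpotent connection, cf.\ \cite[Thm.~6.6]{b-o}. The functor $F^*$ on crystals is locally the pullback along a lift of Frobenius. Such a lift is faithfully flat, so $F^*$ is exact. On crystals killed by $p$ it is the usual Frobenius pullback.

The degree of a coherent sheaf on $C$ is its Euler characteristic minus $1-\gamma$ times its rank. For a coherent $\mc O_{\mc C}$-module $T$ killed by a power of $p$, we put
\[\deg T:=\sum_{j\geq0}\deg(p^jT/p^{j+1}T).\]
This is additive in short exact sequences, because the Euler characteristic (computed with lengths over $W(k)$) and the generic length are additive.

Let $M$ be an isocrystal, i.e.\ a crystal with $p$ inverted. A \textbf{lattice} in $M$ is a horizontal coherent submodule $\Lambda$ with $\Lambda[1/p]=M$. We do not require lattices to be locally free, so sums and intersections of two lattices are lattices. A lattice is flat over $W(k)$. Hence $\deg(\Lambda/p\Lambda)$ is the degree of the corresponding vector bundle on the generic fibre of $\mc C$. This bundle has a connection and lives in characteristic zero, so
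\begin{equation}\label{degzero}
\deg(\Lambda/p\Lambda)=0.
\end{equation}

\begin{defn}
Let $\Lambda$ and $\Lambda'$ be lattices in $M$. Their \textbf{relative degree} is $\delta(\Lambda,\Lambda'):=\deg(\Lambda/p^n\Lambda')$ for $n$ large. For $j\in\Z$, we denote by $\Fil_j(\Lambda,\Lambda')$ the image of $\Lambda\cap p^{-j}\Lambda'$ in $\Lambda/p\Lambda$.
\end{defn}

By (\ref{degzero}), $\delta$ does not depend on $n$, and does not change if either lattice is multiplied by a power of $p$. The subsheaves $\Fil_j$ are horizontal. They are zero for $j\ll0$ and equal to $\Lambda/p\Lambda$ for $j\gg0$.

\begin{lem}\label{reldeg}
For lattices $\Lambda,\Lambda',\Lambda''$ in $M$ we have the following.
\begin{enumerate}[(1)]
\item $\delta(\Lambda,\Lambda'')=\delta(\Lambda,\Lambda')+\delta(\Lambda',\Lambda'')$.
\item $\delta(F^*\Lambda,F^*\Lambda')=p\,\delta(\Lambda,\Lambda')$.
\item $\delta(\Lambda,\Lambda')=-\sum_{j\in\Z}\deg\Fil_j(\Lambda,\Lambda')$.
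\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $\Lambda''\subset\Lambda'\subset\Lambda$. Part (1) is then the additivity of the degree. Part (2) holds because $F^*$ is exact and multiplies degrees on $C$ by $p$. For (3), let $T=\Lambda/\Lambda'$. We have $\Fil_j=0$ for $j<0$. For $j\geq0$, multiplication by $p^j$ identifies $(\Lambda/p\Lambda)/\Fil_j$ with $p^jT/p^{j+1}T$. Now use (\ref{degzero}).
\end{proof}

\begin{defn}
Let $M$ be an $F$-isocrystal, with Frobenius $\Phi:F^*M\xrightarrow{\cong}M$. The \textbf{height} of a lattice $\Lambda$ is
\[h(\Lambda):=\frac1p\,\delta\bigl(\Lambda,\Phi(F^*\Lambda)\bigr).\]
We call $\Lambda$ a \textbf{Dieudonn\'e lattice} if $p\Lambda\subset\Phi(F^*\Lambda)\subset\Lambda$.
\end{defn}

Since $F^*$ is exact, sums and intersections of two Dieudonn\'e lattices are Dieudonn\'e lattices. For an abelian scheme $B$ over $C$, we write $\DD(B)$ for its contravariant Dieudonn\'e crystal. It is a Dieudonn\'e lattice in $\DD(B)[1/p]$.

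\begin{lem}\label{heights}
\begin{enumerate}[(1)]
\item For an abelian scheme $B$ over $C$ we have $h(\DD(B))=h(B)$.
\item For lattices $\Lambda,\Lambda'$ in $M$ we have $h(\Lambda')=h(\Lambda)+\frac{p-1}{p}\,\delta(\Lambda,\Lambda')$.
\item For such lattices, $h(\Lambda\cap\Lambda')+h(\Lambda+\Lambda')=h(\Lambda)+h(\Lambda')$.
\end{enumerate}
\end{lem}
\begin{proof}
The Verschiebung identifies the cokernel of $\Phi$ on $\DD(B)$ with $F^*\omega_B$, which gives (1). By Lemma \ref{reldeg} (1) and (2),
\[\delta\bigl(\Lambda',\Phi(F^*\Lambda')\bigr)=-\delta(\Lambda,\Lambda')+\delta\bigl(\Lambda,\Phi(F^*\Lambda)\bigr)+p\,\delta(\Lambda,\Lambda'),\]
which is (2). Part (3) follows from (2) and $\Lambda/(\Lambda\cap\Lambda')\cong(\Lambda+\Lambda')/\Lambda'$.
\end{proof}

\subsection{Dieudonn\'e lattices in a symmetric square}
From now on $p$ is odd, $r\geq1$ is an integer, and $d:=2r$.

\begin{defn}\label{block}
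A \textbf{block system of degree $b>0$} on $C$ consists of locally free crystals $L_i$ of rank two and injective maps $\Phi_i:F^*L_i\to L_{i+1}$, for $i\in\Z/d\Z$, with the following properties. Here $H_i:=L_i/pL_i$.
\begin{enumerate}[(a)]
\item For $0\leq i<r$, the cokernel of $\Phi_i$ is a line bundle on $C$. The kernel of $\Phi_i$ modulo $p$ is $F^*\omega_i$, where $\omega_i\subset H_i$ is a line subbundle of degree $b$ which is not horizontal.
\item For $r\leq i<d$, the map $\Phi_i$ is an isomorphism.
\end{enumerate}
\end{defn}

Fix a block system, and put $N_i:=\Sym^2L_i$ and $G_i:=\Sym^2H_i$. For $0\leq i<r$, let $Q_{i+1}\subset H_{i+1}$ be the image of $\Phi_i$ modulo $p$. It is a horizontal line subbundle isomorphic to $F^*(H_i/\omega_i)$, so it has degree $-pb$. For any line subbundle $P\subset H_i$, we have subbundles $P^2\subset PH_i\subset G_i$ of rank one and two. Both have degree $2\deg P$, as $\deg H_i=0$.

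\begin{lem}\label{semistable}
\begin{enumerate}[(1)]
\item For $0\leq i<r$, no proper horizontal subbundle of $G_i$ contains $\omega_i^2$.
\item For every $i$, every horizontal subsheaf of $G_i$ has degree at most $0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $0\leq i<r$. Let $x$ generate the generic fibre of $\omega_i$, and let $\partial$ be a non-zero derivation of $K$. Then $x$ and $y:=\partial x$ are linearly independent. As $p$ is odd, the vectors $x^2$, $\partial(x^2)=2xy$ and $\partial^2(x^2)=2y^2+2x\,\partial y$ form a basis of the generic fibre of $G_i$. This proves (1).

For (2) it suffices to treat proper subbundles, since saturation does not decrease the degree and $\deg G_i=0$. If $i<r$, such a subbundle injects into $G_i/\omega_i^2$ by (1). This quotient is an extension of line bundles of degrees $0$ and $-2b$, so all its subsheaves have degree at most $0$. If $r\leq i<d$, we apply $F^{(d-i)*}$ and use $F^{(d-i)*}G_i\cong G_0$.
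\end{proof}

Choose constants $u_i\in W(k)[1/p]^\times$. We make $M:=\bigoplus_iN_i[1/p]$ into an $F$-isocrystal by means of the maps $u_i\Sym^2\Phi_i$. A lattice in $M$ is called \textbf{graded} if it has the form $\bigoplus_i\Lambda_i$ with $\Lambda_i\subset N_i[1/p]$. The next lemma says that a graded Dieudonn\'e lattice must differ from $N:=\bigoplus_iN_i$ along subbundles of very negative degree.

\begin{lem}\label{key}
Let $\Lambda$ be a graded Dieudonn\'e lattice in $M$, and let $0\leq j<r$. Then
\[\delta(N_{r+j},\Lambda_{r+j})\geq2(r-j)\,p^{j+1}b.\]
\end{lem}
\begin{proof}
Put $n:=r+j$. Let $\varphi:F^{n*}L_0\to L_n$ be the composition of the pullbacks of $\Phi_0,\dots,\Phi_{n-1}$, and let $\Psi:=\Sym^2\varphi$. Under the isomorphism $F^{j*}H_r\cong H_n$, the bundle $F^{j*}Q_r$ becomes a line subbundle $P\subset H_n$ of degree $-p^{j+1}b$.

We first work over the completed local ring $R$ of $\mc C$ at its generic point, a discrete valuation ring with uniformizer $p$ and residue field $K$. We keep the same names for the induced $R$-modules. For $0<i<r$ we have $Q_i\neq\omega_i$, because only the first of these is horizontal. Hence $\varphi$ has rank one modulo $p$, with kernel $F^{n*}\omega_0$ and image $P$. Its determinant has valuation $r$. So there are bases $x_0,x_1$ of $F^{n*}L_0$ and $y_0,y_1$ of $L_n$ with $\varphi(x_0)=y_0$ and $\varphi(x_1)=p^ry_1$. For $a=0,1,2$ put $e_a:=x_0^{2-a}x_1^a$ and $f_a:=y_0^{2-a}y_1^a$. Then
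\[\Psi(e_a)=p^{ar}f_a.\]
Modulo $p$, the vector $e_2$ spans $F^{n*}\omega_0^2$, the vector $f_0$ spans $P^2$, and $f_0,f_1$ span $PH_n$.

The map $\Psi$ is a constant multiple of the $n$-th iterate of the Frobenius of $M$. We are free to multiply $\Lambda_0$ and $\Lambda_n$ separately by powers of $p$. As $\Lambda$ is a Dieudonn\'e lattice, we may thus arrange that
\begin{equation}\label{normalization}
N_0\subset\Lambda_0,\qquad N_0\not\subset p\Lambda_0,\qquad p^n\Lambda_n\subset\Psi(F^{n*}\Lambda_0)\subset\Lambda_n.
\end{equation}
The image of $N_0\cap p\Lambda_0$ in $N_0/pN_0$ is then a proper horizontal subspace. By Lemma \ref{semistable} (1) it does not contain $\omega_0^2$. Since $F^{n*}$ is faithfully flat, we conclude:
\begin{equation}\label{forbidden}
\text{if $e\in F^{n*}N_0$ and $e\equiv e_2\bmod p$, then $e\notin pF^{n*}\Lambda_0$.}
\end{equation}

Let $0\leq m<r-j$. We have $f_0=\Psi(e_0)\in\Lambda_n$, so $\Fil_m(N_n,\Lambda_n)$ contains $P^2$ at the generic point. We claim that it is contained in $PH_n$. Otherwise $p^{-m}\Lambda_n$ contains a vector $f=f_2+\alpha f_1+\beta f_0$ with $\alpha,\beta\in R$. The vector
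\[e:=e_2+p^r\alpha e_1+p^{2r}\beta e_0\]
satisfies $\Psi(e)=p^{2r}f$. By (\ref{normalization}) we have $p^{m+n}f\in\Psi(F^{n*}\Lambda_0)$, that is, $p^{m+n-2r}e\in F^{n*}\Lambda_0$. Since $m+n-2r\leq-1$, this contradicts (\ref{forbidden}).

We now return to $C$. For each of the $r-j$ values of $m$ above, the saturation of $\Fil_m(N_n,\Lambda_n)$ is $P^2$ or $PH_n$. So its degree is at most $-2p^{j+1}b$. All other steps of the filtration have degree at most $0$ by Lemma \ref{semistable} (2). The result follows from Lemma \ref{reldeg} (3).
\end{proof}

\begin{prop}\label{latticebound}
Every graded Dieudonn\'e lattice $\Lambda$ in $M$ satisfies
\[h(\Lambda)\geq2b\,(r+p+p^2+\dots+p^r).\]
\end{prop}
\begin{proof}
For $0\leq i<r$, the map $\Sym^2\Phi_i$ has elementary divisors $1,p,p^2$ at the generic point. The steps $\Fil_0$ and $\Fil_1$ attached to its image in $N_{i+1}$ have saturations $Q_{i+1}^2$ and $Q_{i+1}H_{i+1}$, both of degree $-2pb$. By Lemmas \ref{reldeg} (3) and \ref{semistable} (2), such an index contributes at least $4b$ to $h(N)$. The other indices contribute $0$. Thus $h(N)\geq4rb$.

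The same two lemmas give $\delta(N_i,\Lambda_i)\geq0$ for all $i$. By Lemmas \ref{heights} (2) and \ref{key},
\[h(\Lambda)\geq4rb+2b\sum_{j=0}^{r-1}(r-j)(p^{j+1}-p^j)=4rb+2b\sum_{t=1}^r(p^t-1).\qedhere\]
\end{proof}

\section{Isogeny classes of large height}
In this section $k=\overline\FF_p$, the prime $p$ is odd, and $d=2r$ as before. We realize the $F$-isocrystals of the previous section by abelian schemes.

\subsection{A curve in a unitary Shimura variety}
Choose a totally real field $E^+$ of degree $d$ in which $p$ is inert, and an imaginary quadratic field $E_0$ in which $p$ splits. Let $E:=E^+E_0$, and fix an embedding $\iota:\mc O_{E_0}\to\Z_p$. The embeddings $\mc O_E\to W(k)$ extending $\iota$ can be numbered as $\tau_i=\sigma^i\tau_0$ for $i\in\Z/d\Z$, where $\sigma$ is the Frobenius of $W(k)$. The remaining embeddings are their complex conjugates $\bar\tau_i$.

Let $A$ be an abelian scheme with an $\mc O_E$-action over a $k$-scheme. Its de Rham cohomology and its Hodge bundle decompose into eigenspaces $H_\tau$ and $\omega_\tau$. Frobenius and Verschiebung give exact sequences
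\begin{equation}\label{conjugate}
0\to F^*(H_\tau/\omega_\tau)\to H_{\sigma\tau}\to F^*\omega_\tau\to0.
\end{equation}

\begin{prop}\label{curve}
There are a smooth projective connected curve $C$ over $k$, an integer $b>0$, and an abelian scheme $A$ of dimension $2d$ over $C$ with an $\mc O_E$-action, such that the following hold.
\begin{enumerate}[(1)]
\item $A$ has a polarization of degree prime to $p$ whose Rosati involution induces complex conjugation on $\mc O_E$.
\item Every $H_\tau$ has rank two. For $r\leq i<d$ we have $\omega_{\tau_i}=0$ and $\omega_{\bar\tau_i}=H_{\bar\tau_i}$.
\item For $0\leq i<r$, both $\omega_{\tau_i}$ and $\omega_{\bar\tau_i}$ are line bundles of degree $b$ which are not horizontal.
\item The genus $\gamma$ of $C$ satisfies $2\gamma-2=r(r+1)b$.
\end{enumerate}
\end{prop}
\begin{proof}
Step 1: The Shimura variety. Fix an embedding $W(k)\to\mathbb C$. Choose a hermitian plane over $E$, with a lattice self-dual at $p$, which is indefinite at $\tau_0,\dots,\tau_{r-1}$ and definite at $\tau_r,\dots,\tau_{d-1}$. Consider the associated moduli scheme over $W(k)$ of abelian schemes with the structures in (1), with the ranks prescribed in (2) and (3), and with a sufficiently small level structure prime to $p$. It is non-empty, quasi-projective and smooth of relative dimension $r$, see \cite[\S5]{kot}. It is proper because the plane is definite at some place, see \cite[Thm.~5.3.3.1]{lan}.

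Let $X$ be a connected component of the special fibre, and let $\pi:A\to X$ be the universal abelian scheme, with polarization $\psi$. By \cite[Prop.~2.3.5.2]{lan}, the Kodaira--Spencer maps give an isomorphism
\begin{equation}\label{ks}
\bigoplus_{0\leq i<r}\omega_{\tau_i}\otimes(H_{\tau_i}/\omega_{\tau_i})^{-1}\xrightarrow{\cong}\Omega^1_X.
\end{equation}
The polarization gives a perfect horizontal pairing between $H_\tau$ and $H_{\bar\tau}$, for which $\omega_{\bar\tau}$ is the annihilator of $\omega_\tau$.

Step 2: Chern classes. We compute in the Chow ring of $X$ with rational coefficients. By (\ref{conjugate}) we have $c_j(H_{\sigma\tau})=p^jc_j(H_\tau)$. Since $\sigma^d\tau=\tau$, it follows that $c_1(H_\tau)=c_2(H_\tau)=0$. For $0\leq i<r$ put $\lambda_i:=c_1(\omega_{\tau_i})$, and let $\lambda:=\sum_i\lambda_i$. Then
\[\lambda_i^2=0,\qquad c_1(\omega_{\bar\tau_i})=\lambda_i,\qquad c_1(\omega_A)=c_1(\Omega^1_X)=2\lambda.\]

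Step 3: Theta constants. Let $\mc L$ be the fourth power of the pullback of the Poincar\'e bundle along $(1,\psi)$. It is totally symmetric, its degree is prime to $p$, and all its elementary divisors are divisible by $8$. After replacing $X$ by a connected finite \'etale cover, we can choose a symmetric theta structure on $\mc L$. Then $\pi_*\mc L\cong\mc K^{\oplus n}$ for a line bundle $\mc K$. Evaluation along the zero section defines a morphism $u:X\to\mathbb P^{n-1}$ with $u^*\mc O(1)=\mc K^{-1}$.

By Mumford's theorem \cite[\S6]{mum1}, for types divisible by $8$ the theta constants define an immersion of the moduli scheme of abelian varieties with symmetric theta structure. The map from $X$ to that moduli scheme is unramified by (\ref{ks}). Hence $u$ is unramified, and in particular finite. By \cite[Chap.~I, Thm.~5.1]{f-c}, the line bundle $(\det\pi_*\mc L)^{\otimes2}\otimes(\det\omega_A)^{\otimes n}$ is torsion. Therefore $c_1(u^*\mc O(1))=\lambda$.

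Step 4: The curve. Let $C$ be the preimage under $u$ of the intersection of $r-1$ general hyperplanes. It is smooth by Bertini's theorem for unramified morphisms \cite[Thm.~6.3]{jou}, and connected since $\lambda$ is ample. We have
\[\deg(\lambda_i|_C)=\lambda_i\lambda^{r-1}=(r-1)!\,\lambda_0\cdots\lambda_{r-1}.\]
This number $b$ does not depend on $i$, and $rb=\lambda^r>0$. Adjunction gives $2\gamma-2=(r+1)\lambda^r=r(r+1)b$.

It remains to see that $\omega_{\tau_i}|_C$ is not horizontal; the same then follows for its annihilator $\omega_{\bar\tau_i}|_C$. So we need a point of $C$ at which the tangent line pairs non-trivially with each summand of (\ref{ks}). Take any point of $X$ and any tangent line there with this property. Since $u$ is unramified, there are $r-1$ hyperplanes whose preimages meet transversally at this point, with this tangent line. The projection from the incidence variety to the space of tuples of hyperplanes is smooth there, hence open. So a general tuple also has such a point on its intersection.
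\end{proof}

\subsection{The symmetric square as an abelian scheme}
Let $C$ and $A$ be as in Proposition \ref{curve}. Let $\mc E$ be an elliptic curve over $k$ with an action of $\mc O_{E_0}$ such that $\mc O_{E_0}$ acts on $\omega_{\mc E}$ through the conjugate of $\iota$. It is ordinary, as $p$ splits in $E_0$. Consider the $F$-isocrystal
\[\mc M:=\Sym^2_{E\otimes\Q_p}\bigl(\DD(A)[1/p]\bigr)\otimes_{E_0\otimes\Q_p}\bigl(\DD(\mc E)[1/p]\bigr)^{-1}\]
on $C$, where the exponent $-1$ denotes the dual over $E_0\otimes\Q_p$.

\begin{prop}\label{square}
There is an abelian scheme $B$ of dimension $6r$ over $C$ with $\DD(B)[1/p]\cong\mc M$.
\end{prop}
\begin{proof}
All our data descend to a finite field $\FF_q\supset\FF_{p^d}$. Let $C_0$ be the model of $C$, and let $K_0$ be its function field. Fix a prime $\ell\neq p$, and let $V$ and $T$ be the first $\ell$-adic cohomology groups of $A$ and $\mc E$, regarded as Galois representations of $K_0$.

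Step 1: Tensor products in characteristic zero. Let $A':=A^{(p^r)}$ over $K_0$, with the induced $\mc O_E$-action and polarization. Its signature is that of $A$ shifted by $r$: the space $\omega_{A',\tau_i}$ is zero for $0\leq i<r$ and has dimension one for $r\leq i<d$. The iterated Frobenius $A\to A'$ is an $\mc O_E$-linear isogeny, so the $\ell$-adic cohomology of $A'$ is again $V$.

Let $R_0$ be a Cohen ring of $K_0$. The moduli problems for both signatures are smooth, by Serre--Tate and Grothendieck--Messing theory, see \cite[\S5]{kot}. So $A$ and $A'$ lift, with their $\mc O_E$-actions, to abelian schemes $\tilde A$ and $\tilde A'$ over $R_0$. Let $\tilde{\mc E}$ be the canonical lift of $\mc E$. The three generic fibres and their endomorphism structures are defined over a finitely generated subfield $L$ of $R_0[1/p]$. We take $L$ to contain the images of all $\tau$, and embed it in $\mathbb C$. Consider the motives
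\[h^1(\tilde A)\otimes_Eh^1(\tilde A')\otimes_{E_0}h^1(\tilde{\mc E})^{-1}
\quad\text{and}\quad
{\textstyle\bigwedge^2_E}\,h^1(\tilde A)\otimes_{E_0}h^1(\tilde{\mc E})^{-1}\]
over $L$, in the category of motives for absolute Hodge cycles.

At each $\tau_i$, one of $h^1(\tilde A)$ and $h^1(\tilde A')$ has Hodge types $(1,0),(0,1)$ and the other has types $(0,1),(0,1)$. So at $\tau_i$ both the tensor product and the exterior square involve only the types $(1,1)$ and $(0,2)$. At $\iota$, the motive $h^1(\tilde{\mc E})$ has type $(0,1)$. The two motives above therefore involve only the types $(1,0)$ and $(0,1)$ at every $\tau_i$, and by complex conjugation also at every $\bar\tau_i$.

By Lemma \ref{motives} they are the motives $h^1$ of two abelian varieties over $L$. Over $R_0[1/p]$ their $\ell$-adic cohomology is unramified. So they have good reduction, by the criterion of N\'eron--Ogg--Shafarevich \cite[\S7.4, Thm.~5]{b-l-r}. The reductions are abelian varieties $B_1$ and $B_2$ over $K_0$ whose first cohomology groups are
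\[V\otimes_EV\otimes_{E_0}T^{-1}\quad\text{and}\quad{\textstyle\bigwedge^2_E}V\otimes_{E_0}T^{-1}.\]
Here the operations are taken over $E\otimes\Q_\ell$ and $E_0\otimes\Q_\ell$.

Step 2: The abelian scheme $B$. By Zarhin's theorem (see \cite[Chap.~XII]{mor}), rational Tate modules over $K_0$ are semisimple, and their Galois equivariant homomorphisms are spanned by homomorphisms of abelian varieties. The second representation above is a direct summand of the first. Hence $B_1$ is isogenous to $B_2\times B$ for an abelian variety $B$ over $K_0$ with first cohomology group
\[\Sym^2_EV\otimes_{E_0}T^{-1}.\]
This space has dimension $3\cdot2d$, so $\dim B=3d=6r$. It is unramified on $C_0$, so $B$ extends to an abelian scheme over $C_0$.

Step 3: The $F$-isocrystal of $B$. Let $x$ be a closed point of $C_0$. The trace of an endomorphism of $A_x$ is the same on $\ell$-adic and on crystalline cohomology. Apply this to the products of elements of $\mc O_E$ with powers of the Frobenius endomorphism. It follows that the $E$-linear characteristic polynomial of Frobenius lies in $E[t]$ and is the same for the two cohomology theories. The same holds for $\mc E$ and $E_0$. So the characteristic polynomial of $\mc M$ at $x$ is that of $\Sym^2_EV\otimes_{E_0}T^{-1}$, and hence that of $\DD(B)[1/p]$. In particular both $F$-isocrystals are pure of weight one.

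As $C_0$ is proper, all these $F$-isocrystals are overconvergent. The $F$-isocrystal of an abelian scheme over $C_0$ is semisimple by \cite[Thm.~1.2]{pal}. So is $\mc M$, being a direct summand of a tensor product of semisimple objects in a Tannakian category of characteristic zero. By the Chebotarev theorem of Abe and Tsuzuki \cite[\S3]{abe}, two semisimple pure overconvergent $F$-isocrystals with the same characteristic polynomials at all closed points are isomorphic.

These two references use the $q$-Frobenius and larger coefficient fields. Passing to that setting is an extension of scalars of the $\Q_p$-linear category of $F$-isocrystals, which affects neither semisimplicity nor the existence of an isomorphism. Thus $\DD(B)[1/p]\cong\mc M$, and we conclude by base change to $k$.
\end{proof}

\subsection{The lower bound}

\begin{thm}\label{lower}
Let $p$ be an odd prime and $r\geq1$, and let $B$ be the abelian scheme of dimension $6r$ over $C$ from Proposition \ref{square}. Then $\gamma\geq2$, and every abelian variety $B'$ which is isogenous to $B$ over $K=k(C)$ satisfies
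\[h(B')\geq\frac{4\,(r+p+p^2+\dots+p^r)}{r(r+1)}\,(2\gamma-2).\]
\end{thm}
\begin{proof}
The abelian variety $B'$ and the isogeny extend over $C$, so $\DD(B')$ is a Dieudonn\'e lattice in $\mc M$. By Lemma \ref{heights} (1) and Proposition \ref{curve} (4), it suffices to show that every Dieudonn\'e lattice in $\mc M$ has height at least $4b(r+p+\dots+p^r)$.

Write $\DD(A)=\bigoplus_\tau L_\tau$. By Proposition \ref{curve} and (\ref{conjugate}), the crystals $L_{\tau_i}$ form a block system of degree $b$. So do the crystals $L_{\bar\tau_i}$, once the Frobenius maps with $r\leq i<d$ are divided by $p$. The two eigenspaces of $\DD(\mc E)$ are constant crystals of rank one. Hence $\mc M$ is the direct sum of two $F$-isocrystals of the kind considered in Proposition \ref{latticebound}, and their gradings are the eigenspace decomposition for the action of $\mc O_E\otimes\Z_p$.

By Lemma \ref{semistable} (2), the lattice $\bigoplus_\tau\Sym^2L_\tau$ has no horizontal subsheaf of positive degree modulo $p$. By Lemmas \ref{reldeg} (3) and \ref{heights} (2), its height is a lower bound for the height of every lattice in $\mc M$. Heights lie in $p^{-1}\Z$, so there is a Dieudonn\'e lattice $\Lambda$ of minimal height. By Lemma \ref{heights} (3), the intersection of two Dieudonn\'e lattices of minimal height again has minimal height.

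Let $\Delta$ be the finite group of roots of unity in $\mc O_E\otimes\Z_p\cong W(\FF_{p^d})\times W(\FF_{p^d})$. It acts by automorphisms of the $F$-isocrystal $\mc M$, so it preserves heights. We may therefore replace $\Lambda$ by $\bigcap_{\zeta\in\Delta}\zeta\Lambda$. Since $p$ is odd, $\Delta$ spans $\mc O_E\otimes\Z_p$ over $\Z_p$. So $\Lambda$ is now stable under $\mc O_E\otimes W(k)$, and is the direct sum of its eigenspaces. Proposition \ref{latticebound}, applied to the two summands of $\mc M$, gives the required inequality.
\end{proof}

Let $c(g,p)$ be the smallest real number with the following property: over the function field of any curve over $\overline\FF_p$, every semistable abelian variety of dimension at most $g$ is isogenous to one of height at most $c(g,p)\chi^+$.

\begin{cor}\label{constant}
Let $p$ be odd, $g\geq6$ and $r:=\lfloor g/6\rfloor$. Then
\[\frac{4p^r}{r(r+1)}<c(g,p)\leq2g\,p^{g-1}.\]
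Moreover $c(6,p)\geq2(p+1)$. In particular $c(g,p)$ is unbounded in $p$ for fixed $g\geq6$, and grows exponentially in $g$ for fixed odd $p$.
\end{cor}
\begin{proof}
Combine Theorems \ref{upper} and \ref{lower}, noting that $\kappa(g,p)$ increases with $g$ and is at most $2gp^{g-1}$ for $p\geq3$.
\end{proof}

\begin{rmk}
Isogenies over separable extensions of $K$ do not help. The pullback of a block system along a separable cover of degree $n$ is a block system of degree $nb$. So the proof of Theorem \ref{lower} applies over the cover, and gives $n$ times the same lower bound.
\end{rmk}

\appendix

\section{A lemma on Frobenius pullbacks}
The following estimate is due to Shepherd-Barron \cite{she} and Sun \cite{sun}. We recall the short proof.

\begin{lem}\label{frobenius}
Let $\mc V$ be a vector bundle of rank $n$ on $C$, and put $e:=(n-1)\max(2\gamma-2,0)$. Then
\[\mu_{\max}(F^*\mc V)\leq p\mu_{\max}(\mc V)+e,\qquad\mu_{\min}(F^*\mc V)\geq p\mu_{\min}(\mc V)-e.\]
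\end{lem}
\begin{proof}
Passing to the graded pieces of the Harder--Narasimhan filtration, we may assume that $\mc V$ is semistable. Let $\mc W$ be a non-zero proper step of the Harder--Narasimhan filtration of $F^*\mc V$. It is not horizontal for the canonical connection, since otherwise it would descend to a destabilizing subbundle of $\mc V$. So the linear map $\mc W\to(F^*\mc V/\mc W)\otimes\Omega^1_C$ is non-zero. Hence two consecutive slopes of $F^*\mc V$ differ by at most $2\gamma-2$. It follows that all slopes lie within $e$ of their weighted mean $p\mu(\mc V)$.
\end{proof}

\section{A lemma on motives of weight one}
We use the category of motives for absolute Hodge cycles of \cite[Chap.~II, \S6]{d-m-o-s}. The following is a standard consequence of Deligne's theorem that Hodge cycles on abelian varieties are absolute Hodge \cite[Chap.~I, Thm.~2.11]{d-m-o-s}.

\begin{lem}\label{motives}
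Let $L\subset\mathbb C$ be a finitely generated field, and let $\mathsf M$ be a motive in the Tannakian category generated by the abelian varieties over $L$. Assume that its Betti realization involves only the Hodge types $(1,0)$ and $(0,1)$. Then $\mathsf M\cong h^1(B)$ for an abelian variety $B$ over $L$.
\end{lem}
\begin{proof}
The Betti realization is polarizable, so it is the first cohomology of a complex abelian variety $B_0$. By Deligne's theorem, $\mathsf M_{\mathbb C}\cong h^1(B_0)$ as motives. Hence every conjugate of $B_0$ under $\mr{Aut}(\mathbb C/\overline L)$ is isogenous to $B_0$. After choosing a polarization and a level structure, $B_0$ thus defines a point of a fine moduli scheme whose orbit under this group is countable. Such a point is defined over $\overline L$.

By \cite[Chap.~I, Prop.~2.9]{d-m-o-s}, the isomorphism $\mathsf M\cong h^1(B_0)$ is then defined, along with $B_0$, over a finite extension $L'$ of $L$. So $\mathsf M$ is a direct factor of
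\[\mathsf M\otimes h^0(\mr{Spec}\,L')\cong h^1(\mr{Res}_{L'/L}B_0).\]
The functor $h^1$ is fully faithful on abelian varieties over $L$ up to isogeny. The projector onto $\mathsf M$ therefore cuts out an isogeny factor $B$ of $\mr{Res}_{L'/L}B_0$.
\end{proof}

\end{document}
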